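\documentclass[oneside,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\Lap}{\mathcal L}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\Pin}{\operatorname{Pin}}
\newcommand{\scal}{\operatorname{scal}}
\renewcommand{\phi}{\varphi}

\title{An exotic real projective $4$-space with positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C21, 57R55, 57K40}

\begin{document}

\begin{abstract}
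We construct a metric of positive scalar curvature on a Cappell--Shaneson exotic
$\RP^4$. As a consequence, the standard $4$-sphere has an exotic free involution
which is an isometry of a metric of positive scalar curvature. The metric is
obtained by gluing a cap of Kerr type into a solvmanifold and making a conformal
change. The existence of the conformal factor is reduced to an explicit
inequality on the $2$-sphere.
\end{abstract}

\maketitle

\section{Introduction}

Let $A\in GL(3,\Z)$ be the companion matrix of $x^3-x+1$, and let $X$ be the
mapping torus of $A:T^3\to T^3$. Since $\det A=-1$, the zero section of $X$ is an
orientation reversing loop. Cappell and Shaneson \cite{CS} replaced a
neighborhood of this loop by the complement of a neighborhood of $\RP^1$ in
$\RP^4$. The resulting manifold $Q$ is homeomorphic to $\RP^4$ by \cite{R,HKT},
but it is not diffeomorphic to $\RP^4$, even after connected sums with copies of
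$S^2\times S^2$. This paper is concerned with the question whether an exotic
$\RP^4$ can carry a metric of positive scalar curvature.

The known methods do not decide this question. In dimensions five and higher,
index theory and surgery settle the existence problem for $\Pin^\pm$ manifolds
with fundamental group $\Z/2$; see Botvinnik and Rosenberg \cite{BR}. In
dimension four, Seiberg--Witten theory produces free actions on standard
manifolds which preserve no metric of positive scalar curvature; see LeBrun
\cite{L} and Hanke, Kotschick, and Wehrheim \cite{HKW}. These arguments need an
oriented quotient. Obstructions for certain non-orientable $4$-manifolds were
found by Ruberman and Saveliev \cite{RS} and by Li and Zhang \cite{LZ}, but they
do not apply to a homotopy $\RP^4$. On the constructive side, the surgery
theorem \cite{GL2,SY} gives positive scalar curvature on some exotic
non-orientable manifolds of larger Euler characteristic, such as sums of many
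copies of $\RP^4$ along circles. It does not apply to the description of $Q$
above, because a torus bundle over the circle has no metric of positive scalar
curvature \cite{GL1,SY}.

To the best of our knowledge, the following theorem gives the first metric of
positive scalar curvature on an exotic $\RP^4$.

\begin{introthm}\label{T:main}
The Cappell--Shaneson manifold $Q$ admits a Riemannian metric of positive scalar
curvature. In particular, a closed $4$-manifold of positive scalar curvature
which is homeomorphic to $\RP^4$ need not be diffeomorphic to $\RP^4$.
\end{introthm}

The construction of \cite{CS} involves a choice of gluing, and ours is specified
in Section \ref{S:Q}. We make no claim about the other gluing, about the second
Cappell--Shaneson matrix (see \cite{AR,T}), or about the examples of Fintushel
and Stern \cite{FS}.

\subsection{An outline of the proof}
The manifold $X$ has a locally homogeneous metric of scalar curvature
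$-6\alpha^2$, where $\alpha$ is the logarithmic stretch rate of the monodromy.
This number is small for our matrix. We remove from each fiber a spheroid which
is nearly as large as the lattice allows. We then fill in the resulting boundary,
isometrically, with a cap carrying a modified Euclidean Kerr metric. The
monodromy rotates the spheroid about its axis at a rate $\Omega<1$, and because
of this the cap contributes a definite amount of positive curvature. We show
that this amount exceeds the negative curvature outside of the cap, in the sense
that the conformal Laplacian of the glued metric is positive.

The cap comes from general relativity. Metrics of Kerr type with an arbitrary
radial function go back to Carter \cite{C}. Closing off a Kaluza--Klein circle by
a `bubble' is an idea of Witten \cite{W}, and bubbles of negative mass were found
by Brill and Pfister \cite{BP} and Brill and Horowitz \cite{BH}. Dowker,
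Gauntlett, Gibbons, and Horowitz \cite{DGGH} used Euclidean Kerr metrics to close
off a circle with rotational holonomy in flat space. Our task is to fit such a
bubble into a compact curved background. There is no small parameter in this
problem, so the proof depends on actual constants. They are controlled by
evaluating explicit functions at eight points, with a rigorous error bound.

\subsection{Applications}
Passing to the universal cover gives a result which contrasts with those of
\cite{L,HKW}.

\begin{introcor}\label{C:inv}
The standard $S^4$ admits a metric of positive scalar curvature with a free
isometric involution which is topologically, but not smoothly, conjugate to the
antipodal map.
\end{introcor}

Theorem \ref{T:main} also shows that scalar curvature places no restriction on
the stable smooth type in the following class of manifolds.

\begin{introcor}\label{C:pin}
Every closed smooth non-orientable $4$-manifold with $\pi_1=\Z/2$ and $w_2=0$ is
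both homeomorphic and stably diffeomorphic to a manifold of positive scalar
curvature.
\end{introcor}

\subsection{Organization of the paper}
Section \ref{S:prelim} describes the metric on $X$ and the boundary along which
we glue. Theorem \ref{T:main} is proved in Section \ref{S:main} and its
corollaries in Section \ref{S:cor}. The proof uses three estimates whose
verification is deferred. The first, on the exterior of the cap, is in Section
\ref{S:ext}. The second, on the cap itself, is in Section \ref{S:cap}. The third
is numerical and is in Section \ref{S:num}.

\section{Preliminaries}\label{S:prelim}

\subsection{The manifold $Q$}\label{S:Q}
Let $\lambda=1.32471795\ldots$ be the real root of $x^3-x-1$. Write the other two
roots as $\lambda^{-1/2}e^{\pm i\pi\Omega}$ and set $\alpha=(\log\lambda)/2\pi$.
Then
\[
\alpha=0.04475430\ldots,\qquad \Omega=0.77595513\ldots
\]
Use coordinates $y=(x,z)$ on $\R^3=\R\times\C$, and define
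\[
L(x,z)=(2\alpha x,\,(-\alpha+i\Omega)z),\qquad
x_0=\frac1{\sqrt5\,\alpha},\qquad z_0=\frac1{\sqrt{22}\,\alpha}.
\]
Embed the ring $\Z[\lambda]$ in $\R\times\C$ by sending $\lambda$ to
$(\lambda,\lambda^{-1/2}e^{i\pi\Omega})$. Let $\Gamma$ be its image under the map
\[
(x,z)\longmapsto(1+\ep)\left(\tfrac2{\sqrt3}\,x_0\,x,\ \sqrt{\tfrac83}\,z_0\,z\right),
\]
where $\ep>0$ is a small number to be fixed in Section \ref{S:ext}. The map
$-e^{\pi L}$ acts on $\Gamma$ as multiplication by $-\lambda$, whose matrix is $A$
in a suitable basis. Therefore $X$ is the quotient of $\R^3\times\R$ by the maps
\[
(y,\phi)\mapsto(y+e^{-\phi L}v,\phi),\quad v\in\Gamma,
\qquad\text{and}\qquad \tau(y,\phi)=(-y,\phi+\pi).
\]
These maps preserve the metric
\begin{equation}\label{E:sol}
g=d\phi^2+|dy+Ly\,d\phi|^2 .
\end{equation}
In the coordinates $(x',z')=e^{\phi L}y$, we have
$g=d\phi^2+e^{-4\alpha\phi}dx'^2+e^{2\alpha\phi}|dz'|^2$, hence
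$\scal_g=-6\alpha^2$. The volume form is $dy\,d\phi$. We will work on the
orientation cover $\tilde X$, where $\phi\in S^1=\R/2\pi\Z$ and the fiber over
$\phi$ is the flat torus $\R^3/e^{-\phi L}\Gamma$.

Let $U$ be the solid spheroid $x^2/x_0^2+|z|^2/z_0^2\le1$. It is the unit ball in
the \emph{normalized coordinates} $(x/x_0,z/z_0)$. Non-zero elements of
$\Z[\lambda]$ have norm at least one in absolute value, and $e^{-\phi L}$
preserves $x|z|^2$. In normalized coordinates, a non-zero vector of
$e^{-\phi L}\Gamma$ therefore satisfies $|x||z|^2>16/3^{3/2}$, and hence
\[
x^2+|z|^2\ \ge\ 3\,(x^2|z|^4/4)^{1/3}\ >\ 4 .
\]
It follows that $U\times S^1$ embeds in $\tilde X$. Set
\[
M=\tilde X-\operatorname{int}(U\times S^1),\qquad C=D^2\times S^2,\qquad
Q=(M\cup C)/\tau .
\]
Here, $\p U$ is identified with $S^2$ by the normalized coordinates, $\phi$ is the
angle on $\p D^2$, and $\tau$ acts on $C$ by $(-1,-1)$. The quotient $C/\tau$ is
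the complement of a neighborhood of $\RP^1$ in $\RP^4$, so this is the
construction of \cite{CS}. We will also use the involution $\iota$ of $M\cup C$
given by $(y,\phi)\mapsto(-y,\phi)$ on $M$ and by $(1,-1)$ on $C$. It commutes
with $\tau$.

Since $\det(A^2-I)=1$, we have $\pi_1(Q)=\Z/2$. Also $\chi(Q)=1$, so $Q$ is
homeomorphic to $\RP^4$ by \cite{HKT}. Both $\Pin^+$ structures on $X$ represent
$8\in\Omega_4^{\Pin^+}=\Z/16$ by \cite[Proposition 7.3]{S}, and $Q$ is $\Pin^+$
bordant to $X\sqcup\RP^4$. The two $\Pin^+$ structures on $Q$ therefore
represent $8\pm1$, while those on $\RP^4$ represent $\pm1$. This shows that $Q$
is exotic.

\subsection{The conformal Laplacian}
For a compact Riemannian $4$-manifold $Z$ with boundary, define
\[
\E_Z(u)=\int_Z\left(6|\nabla u|^2+\scal\cdot u^2\right)+2\int_{\p Z}Hu^2 ,
\]
where the mean curvature $H$ is positive for a Euclidean ball. This form is
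conformally invariant: its value on $u$ for the metric $F^2g$ equals its value on
$Fu$ for the metric $g$.

Suppose that a closed connected manifold $Z=Z_1\cup Z_2$ is the union of two such
pieces, whose metrics agree on their common boundary. The lowest eigenvalue of
$\E_{Z_1}+\E_{Z_2}$ on $L^2_1(Z)$ is simple. By the maximum principle and
elliptic regularity, it has a positive continuous eigenfunction $u$ which is
smooth up to the boundary on each $Z_i$.

\begin{lem}\label{L:glue}
If $\E_{Z_1}(u)+\E_{Z_2}(u)>0$ then $Z$ admits a metric of positive scalar
curvature.
\end{lem}

\begin{proof}
Multiply both metrics by $u^2$. By the Euler--Lagrange equations, the new metrics
have positive scalar curvature, and their boundary mean curvatures add up to
zero. They still agree on the boundary. Two metrics of positive scalar curvature
with the same boundary metric and $H_1+H_2\ge0$ can be smoothed to a metric of
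positive scalar curvature on the union; see \cite{M,BaH}.
\end{proof}

\subsection{The geometry of the boundary}\label{S:bdry}
Parametrize $\p U$ by $y=(x_0\cos\vartheta,\,z_0\sin\vartheta\,e^{i\psi})$, and let
$d\omega$ be the standard measure of total mass one on the sphere with polar
coordinates $(\vartheta,\psi)$. Means $\bar f$, norms $\|f\|$, and gradients
$\nabla f$ of functions on $S^2$ will refer to this sphere and this measure. Set
$s=\cos^2\vartheta$ and
\begin{gather*}
\mu=\frac{198}{115},\qquad m=1+(\mu-1)s,\qquad F^2=\frac{23}{22}\,m,\qquad
N=23-23s+9s^2,\qquad b^2=\frac1{23\alpha^2},\\
\sigma=\sigma_0\,\frac{621-276s+51s^2}{N},\qquad
\sigma_0=2\alpha^2x_0z_0^2=0.908422\ldots
\end{gather*}
We need a second polar angle $\theta$, defined by
$\tan\theta=\mu^{-1/2}\tan\vartheta$. It satisfies
$\sin\theta=m^{-1/2}\sin\vartheta$ and $d\theta=(\sqrt\mu/m)\,d\vartheta$. The
normalized round measure in the coordinates $(\theta,\psi)$ is $j\,d\omega$, where
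$j=\sqrt\mu\,m^{-3/2}$. We put $J=jF^2$, and note that $J\ge23/22$. If $\Lap$ is
the round Laplacian in these coordinates then, for a function $G(s)$,
\begin{equation}\label{E:der}
G_{\theta\theta}=\frac m\mu\Big(4s(1-s)(mG')'+2(1-2s)\,mG'\Big),\qquad
\Lap G=G_{\theta\theta}-2s\,mG' .
\end{equation}

\begin{lem}\label{L:bdry}
(1) There is a smooth function $\chi(s)$ with $\chi_\theta^2\le52.65\,s(1-s)$ such
that, in the coordinates $\phi'=\phi+\chi$ and $\psi'=\psi-\Omega\chi$, the metric
on $\p M$ is
\begin{equation}\label{E:bdry}
F^2\left(d\phi'^2+b^2\sin^2\theta\,(d\psi'+\Omega\,d\phi')^2
+\tfrac19\,b^2N\,d\theta^2\right).
\end{equation}
(2) The boundary term of $\E_M(u)$ equals
$-4\pi\iint\sigma u^2\,d\omega\,d\phi$.
\end{lem}

\begin{proof}
Let $\mathbf p=(x,|z|)$ and $\mathbf S=(2\alpha x,-\alpha|z|)$. On $\p U$, we have
$1+|\mathbf S|^2=F^2$, and \eqref{E:sol} becomes
\[
F^2\left(d\phi+F^{-2}\,\mathbf S\cdot d\mathbf p\right)^2
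+|z|^2(d\psi+\Omega\,d\phi)^2
+F^{-2}\left(|d\mathbf p|^2+(\mathbf S\times d\mathbf p)^2\right).
\]
Here $|z|=Fb\sin\theta$ and
$|d\mathbf p|^2+(\mathbf S\times d\mathbf p)^2=N\,d\vartheta^2/(110\alpha^2)$.
Define $\chi$ by $d\chi=F^{-2}\,\mathbf S\cdot d\mathbf p$. This gives
\eqref{E:bdry}, with
$\chi_\theta^2=\mu^{-1}(22/23)^2\alpha^2(2x_0^2+z_0^2)^2\,s(1-s)$.

For (2), rescale so that $\alpha=1$ and let $f=(5x^2+22|z|^2)/2$. The
$y$-component of the gradient of $f$ is $\mathbf G=(5x,22z)+h\,Ly$, where
$h=10x^2-22|z|^2$. Its squared norm in the metric $g$ is
$n^2=25x^2+484|z|^2+h^2$. On $\p U$,
\[
n^2=N,\qquad \operatorname{div}\mathbf G=51+6s,\qquad
\tfrac12\,\mathbf G(n^2)=552-759s+270s^2+54s^3 .
\]
The mean curvature of $U\times S^1$ is $\operatorname{div}(\mathbf G/n)$, and the
area element is $4\pi x_0z_0^2\,n\,d\omega\,d\phi$. Their product is
$4\pi x_0z_0^2\,(621-276s+51s^2)N^{-1}d\omega\,d\phi$. Undo the rescaling and
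change the sign of the normal to get the result.
\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:main}

\subsection{Three estimates}
Fix the constant $W_0=0.715$. The first estimate moves the negative curvature of
$M$ to its boundary.

\begin{pro}\label{P:ext}
For all sufficiently small $\ep>0$, there is a continuous $\iota$-invariant
function $W$ on $S^1\times S^2$ such that, for all $u$,
\[
\E_M(u)\ \ge\ -4\pi\iint(\sigma+W)\,u^2\,d\omega\,d\phi ,
\]
and such that $0\le W\le3.84$, $\ \bar W\le W_0$, and $\|W-W_0\|\le0.7$ on each
sphere $\{\phi\}\times S^2$.
\end{pro}

The second estimate reduces the problem to a family of inequalities on $S^2$. We
write $W'=W-W_0$.

\begin{pro}\label{P:cap}
There is a metric on $C$, invariant under $\tau$ and $\iota$, which matches $g$ on
the boundary after an equivariant isotopy of the gluing map, and which has the
following property. There are coordinates
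$(t,\phi,\omega)\in(0,1]\times S^1\times S^2$ on $C-(\{0\}\times S^2)$ such that
\begin{multline}\label{E:cap}
\frac1{4\pi}\,\E_C(u)-\iint(\sigma+W)\,u^2\,d\omega\,d\phi\\
\ge\ \int_0^1\!\!\iint\Big(5.1\,|\nabla v|^2+(V-KW'-K_2W'^2)\,v^2\Big)\,
d\omega\,d\phi\,dt
\end{multline}
for all $u$. Here, $v$ is the product of $u$ and a fixed positive function of $t$
and $s$, and $V$, $K$, $K_2$ are explicit functions of $s$ with $0\le K\le1.18$
and $0\le K_2\le1/177$.
\end{pro}

For a function $f=\sum_{\ell>0}f_\ell$ of mean zero, expanded in spherical
harmonics, let $\|f\|_{-1}^2=\sum\|f_\ell\|^2/\ell(\ell+1)$.

\begin{pro}\label{P:num}
The functions $V$ and $K$ satisfy
\[
\bar V\ge0.16,\qquad \|V-\bar V\|\le0.64,\qquad
\|V-\bar V\|_{-1}\le0.155,\qquad \|K-1\|\le0.09 .
\]
\end{pro}

\subsection{The proof}
Let $u>0$ be the first eigenfunction on $Q$, lifted to $M\cup C$. The first
eigenvalue is simple, so $u$ is invariant under $\iota$. Hence $v$ is a non-zero
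even function on each sphere $\{(t,\phi)\}\times S^2$. By Lemma \ref{L:glue} and
Propositions \ref{P:ext} and \ref{P:cap}, it suffices to show that the integral
over each of these spheres in \eqref{E:cap} is positive.

Fix $(t,\phi)$ and write $Z=KW'+K_2W'^2$ and $P=V-Z$. These functions are even.
The mean of $W'$ is non-positive and $|W'|\le3.13$, so
\begin{gather*}
\bar Z\ \le\ \|K-1\|\,\|W'\|+\|W'\|^2/177\ \le\ 0.066,\\
\|Z\|\ \le\ (1.18+3.13/177)\cdot0.7\ \le\ 0.84 .
\end{gather*}
An even function of mean zero only has harmonics of degrees $\ell\ge2$. For
$P_1=P-\bar P$, we conclude that
\[
\bar P\ge0.09,\qquad \|P_1\|\le0.64+0.84<1.5,\qquad
\|P_1\|_{-1}\le0.155+0.84/\sqrt6<0.5 .
\]
Write $v=\bar v+v_1$. The sharp Sobolev inequality of Lieb and Beckner
\cite{Be} states that $\|f\|_{L^4}^2\le\sum(2\ell+1)\|f_\ell\|^2$ on $S^2$ with
the measure $d\omega$. Since $v_1$ only has harmonics of degrees $\ell\ge2$, it
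gives $\|v_1\|_{L^4}^2\le\frac56\|\nabla v\|^2$. Therefore,
\begin{align*}
\int\left(5.1\,|\nabla v|^2+Pv^2\right)d\omega
&=5.1\,\|\nabla v\|^2+\bar P\,\|v\|^2
+2\bar v\int P_1v_1\,d\omega+\int P_1v_1^2\,d\omega\\
&\ge\ 3.85\,\|\nabla v\|^2-|\bar v|\,\|\nabla v\|+0.09\,\bar v^2 .
\end{align*}
The last expression is positive because $3.85\cdot0.09>1/4$. This completes the
proof of Theorem \ref{T:main}. \qed

\section{Proof of Corollaries \ref{C:inv} and \ref{C:pin}}\label{S:cor}

\begin{proof}[Proof of Corollary \ref{C:inv}]
The universal cover $M\cup C$ of $Q$ is a Cappell--Shaneson homotopy sphere
associated with $A^2$. For both framings, this manifold is diffeomorphic to $S^4$
by Akbulut and Kirby \cite{AK} and Gompf \cite{G}. Pull back the metric of
Theorem \ref{T:main} and use the covering involution. A homeomorphism
$Q\to\RP^4$ lifts to a topological conjugacy with the antipodal map, while a
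smooth conjugacy would descend to a diffeomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:pin}]
Such a manifold $Z$ has two $\Pin^+$ structures, with classes $\pm[Z]\in\Z/16$.
Its homeomorphism type is determined by $\chi(Z)$ and $\pm[Z]$ modulo $8$, and is
realized by a sum $Z_0$ of copies of $\RP^4$ along orientation reversing circles,
connected sum with copies of $S^2\times S^2$; see \cite{HKT}. Its stable
diffeomorphism type is determined by $\chi(Z)$ and $\pm[Z]$; see
\cite[Theorem B]{S}. In the description of $Z_0$, replace one copy of $\RP^4$ of
class $\pm1$ by $Q$ with the $\Pin^+$ structure of class $8\pm1$. We obtain a
manifold $Z_1$ with the same fundamental group and Euler characteristic, and
with $[Z_1]=[Z_0]+8$. One of $Z_0$ and $Z_1$ is therefore homeomorphic and stably
diffeomorphic to $Z$. Sums along submanifolds of codimension at least three
preserve positive scalar curvature \cite{GL2,SY}, so both $Z_0$ and $Z_1$ admit
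it.
\end{proof}

\section{The exterior}\label{S:ext}

In this section, we prove Proposition \ref{P:ext}. We use normalized coordinates
and carry out the estimates for $\ep=0$. The upper bounds we obtain for $W$,
$\bar W$, and $\|W-W_0\|$ are strictly smaller than those required, so they
persist for small $\ep>0$, uniformly in $\phi$.

\subsection{Voronoi cells}
Let $R(\phi,\omega)\ge1$ be the radial function of the Voronoi cell of the lattice
$e^{-\phi L}\Gamma$, and let $T=R^3$. The ring $\Z[\lambda]$ has discriminant
$-23$, so this lattice has covolume $8\sqrt{23/27}$. Therefore,
\[
\bar T=\frac6\pi\sqrt{\frac{23}{27}}=1.76272\ldots
\]

\begin{lem}\label{L:vor}
For all $\phi$, we have $R<1.7$ and $\|T-\bar T\|\le0.691$.
\end{lem}

\begin{proof}
The lattice vector corresponding to $\lambda^i$ has squared length $4\,n(\xi)$,
where
\[
n(\xi)=\frac{\xi^2}3+\frac2{3\xi},\qquad \xi=\lambda^{\,i-\phi/\pi}.
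\]
Choose $i$ so that $\lambda^{-2}\le\xi\le\lambda^{-1}$. The vectors corresponding
to $\lambda^i$, $\lambda^{i+1}$, and $-\lambda^{i+3}$ add up to zero, and the
first two extend to a basis of the lattice. Their squared lengths lie in
$[4,6]$, so their pairwise inner products are negative. Denote these inner
products by $-4p_1$, $-4p_2$, $-4p_3$, and let $e_1,e_2,e_3$ be the elementary
symmetric polynomials in $p_1,p_2,p_3$. The function
\[
e_1=\tfrac12\left(n(\xi)+n(\lambda\xi)+n(\lambda^3\xi)\right)
\]
is convex in $\xi$. Evaluating at the endpoints gives $e_1\le1.74$. The number
$16e_2$ is the squared covolume of the planar lattice spanned by our vectors.
Computing it with a cross product, we get
\[
e_2=\frac{2\xi}9\left(2\lambda^2+\frac1\lambda\right)
+\frac4{9\xi^2}\left(\frac1\lambda-\frac{\lambda^2}4\right)\ \ge\ 0.947
\]
by the inequality of arithmetic and geometric means. Also
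$e_2\le e_1^2/3\le1.01$. Consecutive translates of the planar lattice lie at a
squared distance $92/(27e_2)$.

The Gram--Schmidt box of a basis starting with $\lambda^{i+1}$, $\lambda^i$ is a
fundamental domain. With $n_1=n(\lambda\xi)\in[1,1.08]$, it gives
\[
R^2\ \le\ n_1+\frac{e_2}{n_1}+\frac{23}{27e_2}\ \le\ 2.86 .
\]
The second inequality is checked at the corners of the rectangle of values of
$(n_1,e_2)$, by convexity in each variable.

Another fundamental domain is the prism over the Voronoi hexagon of the planar
lattice. The mean of $|y|^2$ over this hexagon is $(e_1+e_3/e_2)/3$, as one sees
by cutting it into twelve right triangles; see also \cite{BS}. The Voronoi cell
minimizes the mean of $|y|^2$ among fundamental domains. Since
$e_3\le e_2^2/(3e_1)$, we obtain
\[
\frac35\,\frac{\overline{T^{5/3}}}{\bar T}\ \le\
\frac13\left(e_1+\frac{e_2}{3e_1}+\frac{23}{27e_2}\right)\ \le\ \frac{2.821}3 ,
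\]
the maximum being at $e_1=1.74$ and $e_2=0.947$. It follows that
$\overline{T^{5/3}}-\bar T^{5/3}\le0.1904$. The second derivative of $T^{5/3}$ is
decreasing. Therefore the inequality
\[
T^{5/3}\ \ge\ \bar T^{5/3}+\tfrac53\,\bar T^{2/3}(T-\bar T)+0.399\,(T-\bar T)^2 ,
\]
which holds at $T=4.92$, holds on all of $[1,4.92]$. Averaging gives
$\|T-\bar T\|^2\le0.1904/0.399<0.691^2$.
\end{proof}

\subsection{Proof of Proposition \ref{P:ext}}
Each fiber of $M$ is the union of the radial segments
$\{l\omega\mid1\le l\le R\}$. The vector $\p/\p l$ has length at most $x_0$ in the
metric $g$, and $\alpha^2x_0^2=1/5$. Therefore,
\[
\int_M\left(6|\nabla u|^2-6\alpha^2u^2\right)\ \ge\
4\pi\iint3\sigma_0\int_1^R(5u_l^2-u^2)\,l^2\,dl\;d\omega\,d\phi .
\]
Fix a segment. Write $u=u(1)+f$ and set
\[
\zeta=\frac{T-1}3,\qquad I=\int_1^Rf_l^2\,l^2\,dl,\qquad
\delta=\int_1^R\frac{R^3-l^3}{3l^2}\,dl=\frac{(R-1)^2(2R+1)}6 .
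\]
By the Cauchy--Schwarz inequality, $\int f^2l^2\,dl\le\delta I$ and
$(\int f\,l^2\,dl)^2\le\zeta\delta I$. Hence
\[
\int_1^R(5u_l^2-u^2)\,l^2\,dl\ \ge\
(5-\delta)I-2|u(1)|\sqrt{\zeta\delta I}-\zeta u(1)^2\ \ge\
-\frac{\zeta}{1-\delta/5}\,u(1)^2 .
\]
For $R\le1.7$, we have $\zeta\le1.305$ and $\delta/5\le0.0552\,\zeta$, so that
$\zeta/(1-\delta/5)\le\zeta+0.06\,\zeta^2$. Together with Lemma
\ref{L:bdry}\,(2), this proves the required inequality for the function
\[
W=3\sigma_0\,(\zeta+0.06\,\zeta^2).
\]
This function is even, because Voronoi cells are centrally symmetric, and
$0\le W<3.84$. We have $\bar\zeta=0.25424\ldots$ and, by Lemma \ref{L:vor},
$\|\zeta-\bar\zeta\|\le0.2304$. It follows that $\bar W\le0.713$. The value of $W$
at $\zeta=\bar\zeta$ is $0.7034\ldots$, so
\[
\|W-W_0\|\ \le\ 3\sigma_0\left(1+0.06\,(1.305+\bar\zeta)\right)\cdot0.2304+0.012
\ <\ 0.7 . \qed
\]

\section{The cap}\label{S:cap}

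In this section, we prove Proposition \ref{P:cap}.

\subsection{The metric}
Let $a=11/2$ and $k=1.09$, and define
\begin{gather*}
r_0=\sqrt{a^2+a/\Omega}=6.110486,\qquad r_1=\sqrt{a^2+b^2}=7.208130,\qquad
w=k(r_1-r_0)=1.196432,\\
\kappa=\frac{2ak^2}\Omega=16.84260,\qquad
\beta=\frac{b^2-\kappa w}{w^2}=1.08709,
\end{gather*}
where the decimals are rounded. For $t\in[0,1]$, set
\[
\gamma=k-(k-1)t,\qquad r=r_0+\frac{wt}{k\gamma},\qquad
D=\kappa wt+\beta w^2t^2,\qquad \Delta=\frac D{\gamma^4}.
\]
Then $dr=w\,dt/\gamma^2$ and $r$ increases from $r_0$ to $r_1$. Viewed as a
function of $r$, the coefficient $\Delta$ satisfies
\begin{equation}\label{E:Delta}
\Delta(r_0)=0,\qquad \Delta'(r_0)=2(r_0^2-a^2),\qquad
\Delta(r_1)=r_1^2-a^2,\qquad \Delta\le r^2-a^2 .
\end{equation}
The inequality holds because $r_1-r\le w(1-t)$ and $2r_1w<b^2$, so that
$r^2-a^2\ge b^2t\ge D$.

Let $\rho^2=r^2-a^2\cos^2\theta$. At $r=r_1$, this equals $d/m$, where
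\[
d=b^2m+a^2(1-s)=51.95714-14.58311\,s .
\]
Define $\nu(s)$ by $e^{2\nu}=b^2Nm/(9d)$, and note that $\nu(1)=0$. Use
$(\sqrt{r-r_0},\,\phi')$ as polar coordinates on $D^2$ and $(\theta,\psi')$ as
polar coordinates on $S^2$. Put $\eta=d\psi'+\Omega\,d\phi'$ and
\begin{gather*}
\hat g=e^{2t\nu}\rho^2\left(\frac{dr^2}\Delta+d\theta^2\right)+G,\\
G=\frac\Delta{\rho^2}\left(d\phi'+a\sin^2\theta\;\eta\right)^2
+\frac{\sin^2\theta}{\rho^2}\left((r^2-a^2)\,\eta-a\,d\phi'\right)^2 .
\end{gather*}
The metric on $C$ will be $F^2\hat g$.

We first check that $\hat g$ is smooth. Let $p=r^2-a^2$ and
$\eta_1=d\psi'+(\Omega-a/p)\,d\phi'$. Without the factor $e^{2t\nu}$, the metric is
\[
\rho^2\Big(\frac{dr^2}\Delta+\frac{\Delta\,d\phi'^2}{p^2}\Big)
+\rho^2(d\theta^2+\sin^2\theta\,\eta_1^2)
+\frac{2a\Delta}p\sin^2\theta\,d\phi'\,\eta_1
+\frac{a^2(\Delta-p-\rho^2)}{\rho^2}\sin^4\theta\,\eta_1^2 .
\]
This is smooth and non-degenerate by \eqref{E:Delta} and the equality
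$p(r_0)=a/\Omega$. The function $e^{2t\nu}-1$ is a smooth multiple of
$(r-r_0)\sin^2\theta$, so inserting the factor preserves smoothness.

If $\Delta$ is replaced by $r^2-a^2$ then $G$ becomes
\begin{equation}\label{E:G0}
G_0=d\phi'^2+(r^2-a^2)\sin^2\theta\;\eta^2 .
\end{equation}
By \eqref{E:Delta}, we have $G\le G_0$, with equality at $r=r_1$. Our choice of
$\nu$ then makes the boundary metric of $F^2\hat g$ equal to \eqref{E:bdry}. We
extend the coordinates $\phi=\phi'-\chi$ and $\psi=\psi'+\Omega\chi$ of Lemma
\ref{L:bdry} to $r>r_0$ by the same formulas, and use them to glue $C$ to $M$.
Since $\chi$ is even, this gluing is equivariantly isotopic to that of Section
\ref{S:Q}, and both $\tau$ and $\iota$ act by isometries.

\subsection{The quadratic form}
Without the factor $e^{2t\nu}$, the metric $\hat g$ belongs to Carter's family
\cite{C} and has scalar curvature $(2-\Delta'')/\rho^2$; see also \cite{GG}. The
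factor only changes the metric on the two-dimensional space of torus orbits,
and it does so conformally. Therefore,
\[
e^{2t\nu}\rho^2\,\scal_{\hat g}=2-\Delta''-2\Delta_0(t\nu),\qquad
\Delta_0=(\sqrt\Delta\,\p_r)^2+\p_\theta^2 .
\]
The volume form is $e^{2t\nu}\rho^2\sin\theta\,dr\,d\theta\,d\psi'\,d\phi'$, and the
area density of a hypersurface $r=\text{const}$ is
$e^{t\nu}\rho\sqrt\Delta\,\sin\theta$. Let $\hat u=Fu$ and
\[
\T(f)=f_\theta^2+e^{2t\nu}\rho^2\,|df|_G^2 ,
\]
where $f_\theta$ is taken at fixed $(\phi',\psi')$ and the last term is the
squared norm of the differential along the torus orbits. Then $\E_C(u)/4\pi$ is
the integral, with respect to $j\,d\omega\,d\phi$, of
\[
\int_{r_0}^{r_1}\Big(6\Delta\hat u_r^2+6\T(\hat u)
+\big(2-\Delta''-2\Delta_0(t\nu)\big)\hat u^2\Big)dr
+\Big(\Delta'+\frac{2\Delta r}{\rho^2}+2\Delta\,\p_r(t\nu)\Big)\hat u^2\Big|_{r=r_1}.
\]
Substitute $\hat u=\gamma f$, integrate by parts, and change the variable from $r$
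to $t$. The identities
\[
6\gamma(\Delta\gamma_r)_r+\Delta''\gamma^2=2\beta\gamma^2,\qquad
\sqrt\Delta\,\p_r=w^{-1}\sqrt D\,\p_t
\]
turn the above expression into
\begin{equation}\label{E:form}
\int_0^1\Big(\frac{6D}w\,f_t^2+6w\,\T(f)+\big(q_0+q_1(t-\tfrac12)\big)f^2\Big)dt
+\Big(c+B_1+\frac{2b^2}w\,\nu\Big)f(1)^2 ,
\end{equation}
where
\begin{gather*}
q_0=2w(1-\beta)-\frac{b^2}w\,\nu-w\,\nu_{\theta\theta},\qquad
q_1=-2w\,(\beta\nu+\nu_{\theta\theta}),\\
c=\kappa+2\beta w-\frac{2(k-1)b^2}w=16.17808,\qquad B_1=\frac{2b^2r_1\,m}d .
\end{gather*}
On the boundary, $f=Fu$. Subtracting $\iint(\sigma+W)u^2\,d\omega\,d\phi$ therefore
replaces the coefficient of $f(1)^2$ in \eqref{E:form} by $Y=Y_0-W'/J$, where
\begin{equation}\label{E:Y0}
Y_0=c+B_1-B_2+\frac{2b^2}w\,\nu,\qquad B_2=\frac{\sigma+W_0}J .
\end{equation}

\begin{lem}\label{L:bounds}
For $0\le s\le1$, we have $0.97\le e^{2\nu}\le1.07$, $\ |q_1|\le8$,
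$\ -10\le Y_0\le6$, and $|Y|\le13$.
\end{lem}

\begin{proof}
Up to rounding, $d\,e^{2\nu}=55.474-15.436s-18.330s^2+15.667s^3$. The cubic
$d\,(e^{2\nu}-0.97)$ has its minimum on $[0,1]$ at its critical point near
$s=0.81$, where it exceeds $0.3$. The cubic
$d\,(1.07-e^{2\nu})=0.120-0.168s+18.330s^2-15.667s^3$ is positive. This proves the
first claim, and gives $-0.016\le\nu\le0.034$.

Next, $2\nu'=N'/N+m'/m-d'/d$, and the three terms lie in $[-1.05,0]$, $[0,0.73]$,
and $[0,0.4]$ respectively. Since $9\le N\le23$ and $N''=18$, we get
$|\nu'|\le0.57$ and $|\nu''|\le1.08$. By \eqref{E:der},
\[
|\nu_{\theta\theta}|\ \le\ 2.3\left(1-(1-2s)^2\right)+2\,|1-2s|\ \le\ 3 ,
\]
hence $|q_1|\le8$.

The derivative of $\sigma$ is $\sigma_0(7935-8832s+1311s^2)/N^2>0$, so both $B_1$
and $B_2$ are increasing. Comparing consecutive rows of Table \ref{Tab} shows
that $12\le B_2-B_1\le25.5$ on all of $[0,1]$. This gives the bounds on $Y_0$.
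The bound on $Y$ follows because $-0.7\le W'/J\le3$.
\end{proof}

\subsection{The radial estimate}

\begin{lem}\label{L:rad}
If $|Y|\le13$ and $|q|\le8$ then, for every smooth function $f$ on $[0,1]$,
\[
\int_0^1\Big(6\kappa t\,f_t^2+q\,(t-\tfrac12)f^2\Big)dt+Yf(1)^2\ \ge\
\Big(Y-\frac{Y^2}{180}-\frac{q^2}{96}\Big)\int_0^1f^2\,dt .
\]
\end{lem}

\begin{proof}
Write $f=f_0+f_1$, where $f_0$ is constant and $\int f_1\,dt=0$, and let
$I=\int t f_t^2\,dt$. We have
\[
f_1(1)=\int tf_t\,dt,\qquad
\int(t-\tfrac12)f_1\,dt=\tfrac12\int t(1-t)f_t\,dt,\qquad
\int f_1^2\,dt\le\Big(\int\sqrt{t(1-t)}\,|f_t|\,dt\Big)^2 .
\]
By the Cauchy--Schwarz inequality, the first two quantities have squares at most
$I/2$ and $I/48$, and the third is at most $I/2$. The left hand side of the
lemma, minus $Y\int f^2\,dt$, is therefore at least
\[
\Big(6\kappa-\frac{|Y|}2-\frac{|q|}4\Big)I
-2|f_0|\Big(\frac{|Y|}{\sqrt2}+\frac{|q|}{\sqrt{48}}\Big)\sqrt I\ \ge\
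-\frac{\big(|Y|+|q|/\sqrt{24}\,\big)^2}{184}\,f_0^2 ,
\]
because the coefficient of $I$ is at least $92$. The last fraction is at most
$Y^2/180+q^2/96$, and $f_0^2\le\int f^2\,dt$.
\end{proof}

Since $D/w\ge\kappa t$, we can apply this lemma to \eqref{E:form} on each radial
segment. The left hand side of \eqref{E:cap} is then bounded from below by
\begin{equation}\label{E:red}
\int_0^1\!\!\iint\bigg(6w\,\T(f)
+\Big(\Lambda-\Big(1-\frac{Y_0}{90}\Big)\frac{W'}J-\frac{W'^2}{180J^2}\Big)f^2\bigg)
\,j\,d\omega\,d\phi\,dt ,
\end{equation}
where
\begin{equation}\label{E:Lambda}
\Lambda=Y_0+q_0-\frac{Y_0^2}{180}-\frac{q_1^2}{96}.
\end{equation}

\subsection{Proof of Proposition \ref{P:cap}}
Let $\Phi=1+s/2-s^2/8$ and write $f=\Phi v$, so that $v=Fu/(\gamma\Phi)$.
Integration by parts in $\theta$ replaces $\T(f)$ in \eqref{E:red} by
$\Phi^2\T(v)-\Phi(\Lap\Phi)\,v^2$. The zero order terms become those of
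\eqref{E:cap}, with
\begin{equation}\label{E:V}
V=j\,\Phi\,(\Lambda\Phi-6w\,\Lap\Phi),\qquad
K=\frac{\Phi^2}{F^2}\Big(1-\frac{Y_0}{90}\Big),\qquad
K_2=\frac{\Phi^2}{180\,F^2J}.
\end{equation}
We have $\Phi^2\le1+s-\frac7{64}s^3\le1.06\,F^2$. The bounds on $K$ and $K_2$ now
follow from Lemma \ref{L:bounds}.

It remains to show that $6w\,j\,\Phi^2\T(v)\ge5.1\,|\nabla v|^2$. The gradient on
the right is taken at fixed $\phi$, not at fixed $\phi'$. Let
$\xi=\p_{\phi'}-\Omega\,\p_{\psi'}$. Then the $\theta$-derivative of $v$ at fixed
$(\phi,\psi)$ is $\tilde v_\theta=v_\theta+\chi_\theta\,\xi v$. Using $G\le G_0$,
formula \eqref{E:G0}, and $\rho^2\ge r^2-a^2$, we obtain
\[
\T(v)\ \ge\ v_\theta^2+0.97\,\rho^2(\xi v)^2+\frac{0.97\,v_\psi^2}{\sin^2\theta}
\ \ge\ \frac{\tilde v_\theta^2}{1+\chi_\theta^2/(0.97\rho^2)}
+\frac{0.97\,v_\psi^2}{\sin^2\theta}.
\]
Now $\rho^2\ge a/\Omega+a^2(1-s)/m$. Together with Lemma \ref{L:bdry}\,(1), this
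gives $\chi_\theta^2/(0.97\rho^2)\le1.56\,s$; after clearing denominators, the
inequality follows from $39.1s^2-24.2s+3.9>0$. Changing from $\theta$ to
$\vartheta$ yields
\[
j\,\Phi^2\,\T(v)\ \ge\ \frac{\Phi^2\sqrt{m/\mu}}{1+1.56s}\;v_\vartheta^2
+0.97\,\Phi^2\sqrt{\mu/m}\;\frac{v_\psi^2}{\sin^2\vartheta}.
\]
The second coefficient is at least $0.97$. The first is at least $0.72$, because
\[
\Phi^2\sqrt m\ \ge\ (1+s-s^2/8)(1+0.312s)\ \ge\ 1+1.312s+0.148s^2\ \ge\
0.72\sqrt\mu\,(1+1.56s).
\]
Since $6w\cdot0.72>5.1$, the proposition is proved. \qed

\section{Numerical estimates}\label{S:num}

In this section, we prove Proposition \ref{P:num}. The mean of a function of
$s=\cos^2\vartheta$ is its integral over $0\le\cos\vartheta\le1$. We compute such
means with the $16$-point Gauss--Legendre rule, which uses eight positive nodes.
Table \ref{Tab} lists the nodes, the weights, and the values obtained from
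formulas \eqref{E:der}, \eqref{E:Y0}, \eqref{E:Lambda}, and \eqref{E:V}. We only
use the values of $B_1$, $B_2$, $V$, and $K$ to within $10^{-3}$.

\begin{table}[ht]
\footnotesize
\setlength{\tabcolsep}{3.5pt}
\begin{tabular}{cc|rrrrrrr|rr}
$\cos\vartheta$ & weight & $B_1$ & $B_2$ & $\nu$ & $\nu_{\theta\theta}$ &
$Y_0$ & $\Lambda$ & $\Lap\Phi$ & $V$ & $K$\\ \hline
$0$ & & $6.023$ & $18.401$ & & & & & & & \\
$0.09501251$ & $0.189451$ & $6.078$ & $18.551$ & $0.03274$ & $-0.009$ &
$4.893$ & $3.968$ & $0.5684$ & $-0.123$ & $0.907$\\
$0.28160355$ & $0.182603$ & $6.513$ & $19.759$ & $0.03185$ & $-0.082$ &
$4.088$ & $3.307$ & $0.4588$ & $0.177$ & $0.932$\\
$0.45801678$ & $0.169157$ & $7.369$ & $22.191$ & $0.02664$ & $-0.171$ &
$2.323$ & $1.804$ & $0.1994$ & $0.644$ & $0.978$\\
$0.61787624$ & $0.149596$ & $8.605$ & $25.777$ & $0.01477$ & $-0.138$ &
$-0.458$ & $-0.772$ & $-0.2320$ & $0.813$ & $1.036$\\
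$0.75540441$ & $0.124629$ & $10.125$ & $30.119$ & $-0.00032$ & $0.133$ &
$-3.828$ & $-4.272$ & $-0.7691$ & $0.198$ & $1.094$\\
$0.86563120$ & $0.095159$ & $11.752$ & $34.292$ & $-0.01013$ & $0.438$ &
$-6.730$ & $-7.540$ & $-1.2592$ & $-0.713$ & $1.135$\\
$0.94457502$ & $0.062254$ & $13.209$ & $37.238$ & $-0.00919$ & $0.288$ &
$-8.184$ & $-8.947$ & $-1.5720$ & $-0.640$ & $1.151$\\
$0.98940093$ & $0.027152$ & $14.172$ & $38.638$ & $-0.00249$ & $-0.237$ &
$-8.378$ & $-8.650$ & $-1.6998$ & $0.286$ & $1.149$\\
$1$ & & $14.416$ & $38.917$ & & & & & & &
\end{tabular}
\medskip
\caption{Values at the Gauss--Legendre nodes}\label{Tab}
\end{table}

Let $P_2=(3s-1)/2$ be the second Legendre polynomial. The quadrature sums for the
four functions we need are
\begin{equation}\label{E:sums}
V:\ 0.164,\qquad V^2:\ 0.258,\qquad VP_2:\ -0.072,\qquad (K-1)^2:\ 0.0076 .
\end{equation}

\subsection{The quadrature error}
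Suppose that a function is analytic and bounded by $B$ in the ellipse with foci
$\pm1$ whose semi-axes add up to $\varrho$. Then the $16$-point rule computes its
integral over $[-1,1]$ with an error of at most
$\frac{64}{15}B\varrho^{-30}/(\varrho^2-1)$; see \cite[Theorem 19.3]{Tr}. We take
$\varrho=\sqrt3$, so the error in a mean is at most $7.5\cdot10^{-8}B$. When
$\cos\vartheta$ lies in this ellipse,
\begin{equation}\label{E:region}
|s-\tfrac12|\le\tfrac56\qquad\text{and}\qquad|4s(1-s)|\le\tfrac{25}9 .
\end{equation}

\begin{lem}\label{L:complex}
In the region \eqref{E:region}, the functions $V$ and $K$ are analytic and satisfy
$|V|\le1500$ and $|K|\le7$.
\end{lem}

\begin{proof}
On the disk $|s-\frac12|\le\frac56$, we have $0.759\le|m|\le1.963$ and
$|d|\ge32.5$. The zeros of $N$ are $\frac12+\delta_0$ and
$\frac12+\bar\delta_0$, where $\delta_0=(14+i\sqrt{299})/18$ and
$|\delta_0|=1.236\ldots$ Both are at a distance at least $0.4$ from any point of
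the disk, and one of them is at a distance at least $0.96$. This proves
analyticity. The inequality
\[
|\delta-\delta_0|\,|\delta-\bar\delta_0|\ \ge\
(|\delta_0|^2-|\delta|^2)\,\sin\arg\delta_0
\]
gives $|N|\ge5.8$. Writing $\sigma/\sigma_0=17/3+(1472-437s)/(3N)$, we obtain
$|\sigma+W_0|\le91$, and then $|B_2|\le94$ and $|B_1|\le19$.

Up to a constant, $2\nu$ is a signed sum of the logarithms of four linear
factors, and $|\nu(\frac12)|\le0.01$. Estimating these logarithms one at a time
gives $|\nu|\le1.6$, $|\nu'|\le2.5$, and $|\nu''|\le4.3$. By \eqref{E:der},
$|\nu_{\theta\theta}|\le52$. It follows that
\[
|Y_0|\le188,\qquad |q_0|\le92,\qquad |q_1|\le129,\qquad |\Lambda|\le651 .
\]
Finally, $|\Phi-0.9\,m|\le0.33$. This implies that $|j\Phi|\le2.1$,
$|j\Phi^2|\le2.1$, and $|\Phi^2/F^2|\le2.2$. Since $|m\Phi'|\le0.7$ and
$|(m\Phi')'|\le0.38$, formula \eqref{E:der} gives $|\Lap\Phi|\le6$. Therefore
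$|V|\le2.1\,(651+44)<1500$ and $|K|\le2.2\,(1+188/90)<7$.
\end{proof}

\subsection{Proof of Proposition \ref{P:num}}
By Lemma \ref{L:complex}, the quadrature errors in \eqref{E:sums} are at most
$0.169$ for $V^2$, at most $2\cdot10^{-4}$ for $V$ and $VP_2$, and at most
$10^{-5}$ for $(K-1)^2$. Allowing also for rounding, we conclude that
\[
\bar V\ge0.16,\qquad \|V\|^2\le0.43,\qquad
|\overline{VP_2}|\le0.074,\qquad \|K-1\|\le0.09 .
\]
In particular, $\|V-\bar V\|^2\le0.405<0.64^2$. The component $V_2$ of $V$ in
degree two has $\|V_2\|^2=5\,(\overline{VP_2})^2\le0.028$, and the remaining
components of $V-\bar V$ have degrees at least four. Hence
\[
\|V-\bar V\|_{-1}^2\ \le\
\Big(\frac16-\frac1{20}\Big)\cdot0.028+\frac{0.405}{20}\ <\ 0.155^2 . \qed
\]

\end{document}
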